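\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Hy}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}

\begin{document}
\title{Stable Kleinian groups without Cannon--Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge4$ we construct a hyperbolic group and a non-rigid representation of it in $\Isom(\Hy^n)$ all of whose small deformations have the following properties.
\begin{enumerate}
\item They are discrete and faithful.
\item They are geometrically infinite and have no Cannon--Thurston map.
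\end{enumerate}
For $n=4$ we also find a torsion-free, purely loxodromic, non-rigid group all of whose small deformations are discrete, faithful and geometrically infinite. Thus Sullivan's stability theorem and the density theorem for Kleinian groups fail from dimension four on. The first construction starts from the free products of Halder, Mj and Sardar, and forces the coincidence of limit points behind their examples to survive every perturbation.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two goals. We show that a discrete group of isometries of $\Hy^n$, $n\geq4$, can survive all small perturbations without being geometrically finite. We also show that the absence of a Cannon--Thurston map can survive them.

Let $\Gamma$ be finitely generated. A representation $\Gamma\to\Isom(\Hy^n)$ is \emph{stable} if all nearby representations are discrete and faithful. It is \emph{locally rigid} if all nearby representations are conjugate to it. Faithful convex cocompact representations are stable. For $n=3$ and $\Gamma$ torsion-free, Sullivan \cite{Sul} proved the converse: a stable representation that is not locally rigid is convex cocompact. Also for $n=3$, the density theorem \cite{NS,Ohs} says that every discrete faithful representation of such a group is a limit of geometrically finite ones.

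\begin{question}\label{qn}
Let $n\geq4$.
\begin{enumerate}
\item Is a stable representation in $\Isom(\Hy^n)$ that is not locally rigid necessarily convex cocompact, or at least geometrically finite?
\item Is every discrete faithful representation of a Gromov hyperbolic group in $\Isom(\Hy^n)$ a limit of geometrically finite ones?
\end{enumerate}
\end{question}

For the first question see the survey of M.~Kapovich \cite[\S11]{Kap}, and see \cite{BPS} for a version in higher rank. The second is the Bers--Sullivan--Thurston density conjecture in higher dimensions. Some hypothesis on $\Gamma$ is needed there, since finitely generated discrete subgroups of $\Isom(\Hy^4)$ need not be finitely presented \cite{KP}.

Tsouvkas \cite{Tso} disproved the analogs of both statements for Anosov representations in higher rank. His examples are quasi-isometric embeddings, and in rank one such representations are convex cocompact. We know of no earlier answer to either part of Question \ref{qn}.

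Cannon--Thurston maps always exist in dimension three \cite{Mj}. Baker and Riley \cite{BR} found a hyperbolic subgroup of a hyperbolic group without one, and Halder, Mj and Sardar \cite{HMS} isolated a general mechanism behind that example. Dular \cite{Dul} recently produced free groups and surface groups without Cannon--Thurston maps in a real hyperbolic space; see also \cite{RH}. These results concern individual representations. Ours concerns an open set of them.

\begin{theorem}\label{thmA}
For every $n\geq4$ there are a hyperbolic group $\Gamma$ and a representation $\rho_0:\Gamma\to\Isom(\Hy^n)$, not locally rigid, such that every $\rho$ sufficiently close to $\rho_0$
\begin{enumerate}
\item is discrete and faithful,
\item has no Cannon--Thurston map and is not geometrically finite.
\end{enumerate}
\end{theorem}

These groups have torsion, and for $n\geq5$ they preserve a copy of $\Hy^4$. Since Sullivan's theorem is about torsion-free groups, we give a second family of examples.

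\begin{theorem}\label{thmB}
There are a torsion-free hyperbolic group $\Gamma$ and a representation $\rho_0:\Gamma\to\Isom^+(\Hy^4)$, not locally rigid, such that every $\rho$ sufficiently close to $\rho_0$ is discrete, faithful and purely loxodromic, and is not geometrically finite.
\end{theorem}

So both parts of Question \ref{qn} have a negative answer for every $n\ge4$, and for $n=4$ this remains so among torsion-free groups without parabolics.

\subsection{Techniques and criteria}
Two ingredients go into Theorem \ref{thmA}.

\smallskip
\noindent\emph{A criterion for the absence of a Cannon--Thurston map.}
The idea we take from \cite{HMS} is the following. Let $K$ be a normal subgroup of $W$, and let $Q<W$ meet $K$ trivially. Form the HNN extension $G=W*_\phi$ along an endomorphism $\phi$ of $Q$, with stable letter $t$. Then $K$ and $t$ generate a free product, yet the attracting point of $t$ is a limit point of $K$. That point is conical, and a criterion derived from \cite{JKLO} rules out a Cannon--Thurston map for $K*\langle t\rangle$.

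In \cite{HMS} the group $G$ is hyperbolic. We take instead for $W$ a reflection group in $\Hy^4$, for $Q$ a cusp group of rank one, and for $t$ a dilation. The image of $G$ is then not discrete. However, it is \emph{locally rigid}, and its subgroup $\Gamma_0=K*\langle t\rangle$ is discrete. A general deformation of $\Gamma_0$ need not preserve the coincidence of limit points, because $\Gamma_0$ does not contain the elements of $G$ that cause it.

\smallskip
\noindent\emph{A criterion for a conjugacy to persist.}
The main technical theorem (Theorem \ref{lock}) repairs this. Suppose a M\"obius transformation $g\notin\Gamma_0$ conjugates one subgroup of $\Gamma_0$ to another. Under a mild hypothesis we enlarge $\Gamma_0$ to a discrete hyperbolic group $\Gamma$ in every small deformation of which the two subgroups are still conjugate. We do this without adjoining $g$. We lay a rigid framework of small balls in the domain of discontinuity, lay its image under $g$ as well, and adjoin elements that force corresponding bars of the two frameworks to have equal lengths. With finitely many such constraints, every small deformation of $\Gamma$ restricts on $\Gamma_0$ to one that extends to a subgroup of index two in $G$, and is therefore trivial.

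Chains of reflections in small balls go back at least to \cite{GLT}, and fiber groups were used in dimension four in \cite{KP}. Imposing equations by means of frameworks is in the spirit of \cite{KM}. Theorem \ref{thmB} makes a fiber group rigid in a different way, using Davis's reflection trick \cite{Dav} and a theorem of Kerckhoff and Storm \cite{KS}.

Section \ref{sec-truss} constructs the frameworks, and Section \ref{sec-lock} proves the technical theorem. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec-app}.

\section{Preliminaries}

Write $\GG=\Isom(\Hy^4)$, $\GG^+$ for its orientation-preserving subgroup and $\g$ for its Lie algebra. The group $\GG$ acts on $S^3=\R^3\cup\{\infty\}$ and on $V=\R^{4,1}$. The limit set and domain of discontinuity of a discrete group $\Gamma$ are $\Lambda(\Gamma)$ and $\Omega(\Gamma)$.

\subsection{Balls}
A \emph{ball} is a closed round ball in $S^3$. We identify a ball $b$ with the corresponding unit spacelike vector of $V$. We write $\hat b$ for the closed half-space of $\Hy^4$ over $b$, and $r_b$ for the reflection in its boundary. Balls $b,b'$ are \emph{orthogonal} if $\langle b,b'\rangle=0$. Externally tangent balls have $\langle b,b'\rangle=-1$.

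We use two elementary facts about a non-trivial element of $\GG^+$. It cannot fix four linearly independent vectors of $V$, and its fixed set in $S^3$ is finite or a circle.

\subsection{Cannon--Thurston maps}
Let a hyperbolic group $\Gamma$ act properly on $\Hy^n$, and let $o\in\Hy^n$. A \emph{Cannon--Thurston map} is a continuous extension of $\gamma\mapsto\gamma o$ to the Gromov compactification of $\Gamma$.

\begin{prop}[{\cite[Proposition 4.1]{HMS}, after \cite{JKLO}}]\label{jklo}
Suppose that sequences $\gamma_j,\gamma_j'$ converge to distinct points of $\partial\Gamma$, while $\gamma_jo$ and $\gamma'_jo$ converge to the same conical limit point. Then there is no Cannon--Thurston map.
\end{prop}

\subsection{Local rigidity}
Let $\rho_0:\Gamma\to\GG$ be a representation of a finitely generated group with $H^1(\Gamma,\g)=0$. By Weil's theorem \cite{Wei}, every $\rho$ near $\rho_0$ is conjugate to $\rho_0$, by an element that tends to $1$ as $\rho\to\rho_0$.

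\begin{lemma}\label{central}
Let $N<\GG$ be discrete and non-elementary, with limit set contained in no round $2$-sphere. Then $\g^N=0$. Moreover there are a finitely generated $F<N$ and a neighborhood $\mathcal O$ of $1\in\GG$ such that, for all $\rho:F\to\GG$ near the inclusion, no non-trivial element of $\mathcal O$ centralizes $\rho(F)$.
\end{lemma}

\begin{proof}
An element of $\GG^+$ centralizing $N$ fixes the attracting points of its loxodromic elements. So it fixes $\Lambda(N)$ pointwise and is trivial. Thus $\g^N=0$, and by finite dimensionality $\g^F=0$ for some finitely generated $F<N$. Then $\g^{\rho(F)}=0$ for $\rho$ near the inclusion. If $X$ is small and $\exp X$ commutes with the generators of $\rho(F)$, then $X\in\g^{\rho(F)}$, because $\exp$ is injective near $0$.
\end{proof}

\subsection{Virtual fibers}

\begin{lemma}\label{fiber}
Let $W$ be a cocompact lattice in $\Isom(\Hy^3)$ and let $\sigma\in W$ have infinite order. Every finite index subgroup of $W$ contains a torsion-free finite index subgroup $H\lhd W$ with a homomorphism $H\to\Z$ whose kernel is a closed surface group containing no non-trivial power of $\sigma$.
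\end{lemma}

\begin{proof}
By \cite{Ag}, $W$ is virtually fibered and virtually special, so it virtually retracts onto an infinite subgroup of $\langle\sigma\rangle$ \cite{HW}. Hence a sufficiently deep $H$ has a fibered class $\chi_1$ and a class $\chi_2$ that is non-zero on $H\cap\langle\sigma\rangle$. Fibered classes form an open cone \cite{Thu}, so $m\chi_1+\chi_2$ works for all large $m$.
\end{proof}

\section{An existence theorem for trusses}\label{sec-truss}

In this section and the next, $\Gamma_0<\GG^+$ is a discrete, non-elementary, torsion-free subgroup that is Gromov hyperbolic. It need not be geometrically finite. It acts freely and properly on $\Omega=\Omega(\Gamma_0)$.

\begin{defn}
A \emph{truss} is a family of balls of two kinds, \emph{joints} and \emph{bars}, such that
\begin{enumerate}
\item distinct joints are disjoint, and distinct bars are disjoint;
\item each bar is orthogonal to two joints and disjoint from all the others.
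\end{enumerate}
A \emph{frame} is a set of five joints that form a basis of $V$, any two of which are the joints of a bar. A \emph{chain} is a finite sequence of frames in which consecutive frames share four joints. A \emph{$\Gamma_0$-truss} is a $\Gamma_0$-invariant truss in $\Omega$ with finitely many orbits of balls.
\end{defn}

\subsection{The group of a truss}

\begin{prop}\label{comb}
Let $B_1,B_1',\dots,B_k,B_k'$ represent the distinct orbits of bars in a $\Gamma_0$-truss. Let $u_j\in\GG$ carry the closure of $S^3\setminus B_j$ onto $B_j'$, and the joints of $B_j$ onto the joints of $B_j'$. Let $\Gamma_1$ be generated by $\Gamma_0$ and the reflections in the joints, and let $\Gamma=\langle\Gamma_1,u_1,\dots,u_k\rangle$.
\begin{enumerate}
\item $\Gamma_1$ is the free product of $\Gamma_0$ with one copy of $\Z/2$ for each orbit of joints.
\item $\Gamma$ is discrete. It is the multiple HNN extension of $\Gamma_1$ with relations $u_jr_eu_j^{-1}=r_{u_je}$, where $e$ is a joint of $B_j$.
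\item $\Gamma$ is hyperbolic and retracts onto $\Gamma_0$.
\end{enumerate}
\end{prop}

\begin{proof}
$(1)$ The half-spaces over the balls form a locally finite family in $\Hy^4$. The group $J$ generated by the reflections in the joints is their free product. It has as a strict fundamental domain the closure $\mathcal D$ of $\Hy^4\setminus\bigcup_e\hat e$. The group $\Gamma_0$ preserves $\mathcal D$ and permutes the joints freely. So $\Gamma_1=J\rtimes\Gamma_0$ is discrete and is the stated free product.

$(2)$ For a bar $B$ with joints $e,e'$, let $E_B=\langle r_e,r_{e'}\rangle$. This infinite dihedral group preserves $\hat B$, and $\hat B=E_B(\hat B\cap\mathcal D)$ since $B$ misses the other joints.

Suppose $w\hat B$ meets $\hat B^*$, where $w\in J$ and $B,B^*$ are bars. Then $w\delta x=\delta^*x^*$ for some $\delta\in E_B$, $\delta^*\in E_{B^*}$, $x\in\hat B\cap\mathcal D$ and $x^*\in\hat B^*\cap\mathcal D$. Hence $x=x^*$, so $B=B^*$. The stabilizer of $x$ in $J$ lies in $E_B$, so $w\in E_B$. It follows that the $\Gamma_1$-translates of the half-spaces $\hat B$ are equal or disjoint, that the stabilizer of $\hat B$ is $E_B$, and that the $2k$ orbits stay distinct.

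Choose $o$ on a geodesic joining two points of $\Lambda(\Gamma_0)$. It lies in no half-space over a ball of the truss. So a small neighborhood $O\subset\mathcal D$ of $o$ misses all $\Gamma_1$-translates of all $\hat B$.

Put $B(j,1)=B_j'$ and $B(j,-1)=B_j$. Then $u_j^\epsilon$ maps the complement of $\hat B(j,-\epsilon)$ into $\hat B(j,\epsilon)$. Let
\[
\gamma=\gamma_0u_{j_1}^{\epsilon_1}\gamma_1\cdots u_{j_l}^{\epsilon_l}\gamma_l,\qquad \gamma_i\in\Gamma_1,\quad l\geq1,
\]
be a reduced word in the HNN extension. Being reduced means that $\gamma_i\hat B(j_{i+1},\epsilon_{i+1})$ is different from, hence disjoint from, $\hat B(j_i,-\epsilon_i)$. By induction from the right, $\gamma o\in\gamma_0\hat B(j_1,\epsilon_1)$. Thus $\gamma o\notin O$. As $\Gamma_1$ is discrete, this proves $(2)$.

$(3)$ The edge groups $E_B$ are two-ended, hence quasiconvex in the hyperbolic group $\Gamma_1$. The axis of $E_B$ lies in $\hat B$. So the stabilizers of two distinct translates of bars have finite intersection. In other words, two distinct edges at a vertex of the Bass--Serre tree have finite common stabilizer. The combination theorem \cite{BF} now shows that $\Gamma$ is hyperbolic. Killing the reflections and the $u_j$ gives the retraction.
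\end{proof}

\subsection{A periodic model}

\begin{lemma}\label{model}
There are independent horizontal translations $\tau_1,\tau_2$ of $\R^3$ and a $\langle\tau_1,\tau_2\rangle$-invariant truss of bounded balls, with finitely many orbits, in which some frame $\F_0$ is joined by chains to $\tau_1\F_0$ and to $\tau_2\F_0$.
\end{lemma}

\begin{proof}
Call five mutually tangent balls with disjoint interiors a \emph{quintuple}. Any four balls of a quintuple lie in exactly one other quintuple; passing to it is a \emph{move}. The balls obtained from one quintuple by repeated moves have disjoint interiors. This is Soddy's packing; see \cite{Boy}.

Fix two balls of a quintuple and send their point of tangency to $\infty$. They become half-spaces bounding a slab. The moves that keep them produce a hexagonal layer of equal balls in the slab. The resulting quintuples correspond to the triangles of a triangular lattice, and moves correspond to crossing edges.

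Start with two horizontal half-spaces $p^\pm$ and three unit balls. The packing contains a hexagonal layer of unit balls and is invariant under the translation lattice $\langle\tau_1,\tau_2\rangle$ of this layer. All its balls other than $p^\pm$ are bounded. For a triangle $\Delta=\{b_1,b_2,b_3\}$ of the layer, the moves keeping $\Delta$ produce a cycle of six quintuples. Let $\F_\Delta$ be the one opposite to $\Delta\cup\{p^+,p^-\}$. It contains neither $p^+$ nor $p^-$.

Let $\Delta'$ be the other triangle containing $b_1,b_2$. In the triangular lattice belonging to the pair $b_1,b_2$, the balls $p^\pm$ are adjacent vertices. The triangles having neither as a vertex form a connected set under crossing edges, and they include $\F_\Delta$ and $\F_{\Delta'}$. So $\F_\Delta$ and $\F_{\Delta'}$ are joined by moves involving only bounded balls. Repeating this, we join $\F_0=\F_\Delta$ to $\tau_1\F_0$ and to $\tau_2\F_0$. Keep only the lattice translates of the finitely many balls used.

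Multiply the radii of these balls by $1-\eta$ to get the joints. Two joints that were tangent have a unique pair of points that are inverse with respect to both. The ball having these points as the ends of a diameter is orthogonal to both joints; declare it a bar. As $\eta\to0$ it shrinks to the point of tangency, which lies on no third ball. By periodicity we have a truss for small $\eta$. The Gram matrix of a quintuple has eigenvalues $2,2,2,2,-3$, so for small $\eta$ the quintuples used become frames.
\end{proof}

\subsection{Pairs of congruent trusses}

\begin{defn}
A \emph{lock} for $\Gamma_0$ is a pair $(g,F)$, where $g\in\GG^+\setminus\Gamma_0$ and $F$ is a finitely generated subgroup of $\Gamma_0\cap g^{-1}\Gamma_0g$ that preserves a connected component of $\Omega\cap g^{-1}\Omega$.
\end{defn}

\begin{prop}\label{exist}
Let $(g_\nu,F_\nu)$ be finitely many locks. There are a $\Gamma_0$-truss $\T$ and $F_\nu$-invariant subtrusses $\T_\nu$ with $g_\nu\T_\nu\subset\T$ such that the following hold.
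\begin{enumerate}
\item Let $B$ run over representatives of the $F_\nu$-orbits of bars in $\T_\nu$, for all $\nu$. Then the bars $B$ and $g_\nu B$ represent each $\Gamma_0$-orbit of bars in $\T$ exactly once.
\item There is a frame $\F_\nu$ in $\T_\nu$ that is joined to $a\F_\nu$ by a chain in $\T_\nu$, for every $a\in F_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_\nu$ be the invariant component in the definition of a lock. Put $M=\Omega/\Gamma_0$ and $M_\nu=U_\nu/F_\nu$. The identity and $g_\nu$ induce local M\"obius isomorphisms $p,p':M_\nu\to M$.

\smallskip
\noindent{\bf Step 1. Disjoint graphs.}
Let $Y_\nu$ be a finite connected subgraph of the planar grid spanned by $\tau_1,\tau_2$, with first Betti number at least the rank of $F_\nu$. Choose $h_\nu:Y_\nu\to M_\nu$ so that $\pi_1(Y_\nu)\to F_\nu$ is onto. We may assume that $h_\nu$ is smooth and regular on the edges, and that near each vertex it is the restriction of an orientation-preserving M\"obius chart.

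The set where $p=p'$ lifts to a locally finite union of fixed sets of elements $\gamma^{-1}g_\nu$ with $\gamma\in\Gamma_0$. These are non-trivial elements of $\GG^+$, so this set has dimension at most one. Since $M_\nu$ has dimension three, we may perturb $h_\nu$ to avoid it. By a further perturbation to general position, the maps $ph_\nu$ and $p'h_\nu$, for all $\nu$, are embeddings with pairwise disjoint images.

Using a normal framing along each edge, extend $h_\nu$ to a smooth map on a neighborhood of $Y_\nu$ in $\R^3$ whose derivative is conformal at each point of $Y_\nu$. On small enough neighborhoods the maps $ph_\nu$ and $p'h_\nu$ are still bi-Lipschitz embeddings with disjoint images.

\smallskip
\noindent{\bf Step 2. Laying the model along the graphs.}
Let $m$ be a large integer. Along each grid edge of the dilated graph $mY_\nu$ place the corresponding translate of one of the two chains of Lemma \ref{model}, with its bars. Scale back by $1/m$. We obtain a finite truss within $O(1/m)$ of $Y_\nu$. Its radii are comparable to $1/m$, and its disjoint balls are at distance at least a constant times $1/m$.

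On a ball of radius $O(1/m)$ about a point of $Y_\nu$, the map $h_\nu$, read in a M\"obius chart, differs from a similarity by $o(1/m)$, uniformly. So the image of each joint is within $o(1/m)$ of a round ball in $M_\nu$. Take that ball as a new joint. For each bar there is then a round ball, orthogonal to its two new joints, within $o(1/m)$ of its image. Take that ball as a new bar.

For large $m$ the required disjointness persists, both in $M_\nu$ and after applying all the maps $p,p'$. Gram matrices of frames change by $o(1)$, so frames remain frames. Let $\T_\nu$ consist of the lifts of the new balls to $U_\nu$, and put $\T=\bigcup_\nu\Gamma_0(\T_\nu\cup g_\nu\T_\nu)$. Then $\T$ is a $\Gamma_0$-truss, and $(1)$ follows from Step 1. A based loop in $Y_\nu$ representing $a$ gives a closed chain in $M_\nu$, whose lift is the chain required in $(2)$.
\end{proof}

\section{Main technical theorem}\label{sec-lock}

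\begin{theorem}\label{lock}
Let $(g_\nu,F_\nu)$ be a non-empty finite family of locks for $\Gamma_0$. There is a discrete hyperbolic group $\Gamma$, with $\Gamma_0<\Gamma<\GG$, which retracts onto $\Gamma_0$ and has the following properties. Let $\rho_0$ denote its inclusion in $\GG$.
\begin{enumerate}
\item For $\rho$ near $\rho_0$ there are $c_\nu\in\GG$, tending to $g_\nu$ as $\rho\to\rho_0$, with
\[
c_\nu\,\rho(a)\,c_\nu^{-1}=\rho(g_\nu ag_\nu^{-1})\qquad\text{for all }a\in F_\nu.
\]
\item If $\rho$ is near $\rho_0$ and agrees with it on $\Gamma_0$, then $\rho$ is discrete and faithful.
\item $\rho_0$ is not locally rigid.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the truss of Proposition \ref{exist}. For each representative bar $B_j\in\T_\nu$ put
\[
B_j'=g_\nu B_j,\qquad u_j=g_\nu r_{B_j}.
\]
The reflection $r_{B_j}$ preserves each joint $e$ of $B_j$, so $u_je=g_\nu e$. Let $\Gamma$ be the group of Proposition \ref{comb}.

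An involution near a reflection is a reflection. So for $\rho$ near $\rho_0$ each joint $e$ determines a ball $e_\rho$ such that $\rho(r_e)$ is the reflection in $e_\rho$. We choose $e_\rho$ near $e$ on orbit representatives and set $(\gamma e)_\rho=\rho(\gamma)e_\rho$ for $\gamma\in\Gamma_0$. For each fixed $e$ we have $e_\rho\to e$ as $\rho\to\rho_0$.

\smallskip
$(1)$ Drop the index $\nu$. If $e$ is a joint of $B_j$, the relation $u_jr_eu_j^{-1}=r_{ge}$ gives $\rho(u_j)e_\rho=\pm(ge)_\rho$, and the sign is $+$ by continuity. Hence
\begin{equation}\label{bar}
\langle e_\rho,e'_\rho\rangle=\langle(ge)_\rho,(ge')_\rho\rangle
\end{equation}
for the two joints $e,e'$ of $B_j$. For $a\in F$ we have $(ae)_\rho=\rho(a)e_\rho$ and $(gae)_\rho=\rho(gag^{-1})(ge)_\rho$. So \eqref{bar} holds for every bar of $\T_\nu$.

Fix chains from $\F_\nu$ to $a\F_\nu$ for finitely many generators $a$ of $F$. For each frame $\F$ in these chains, \eqref{bar} shows that the linear map $c_\F$ with $c_\F(e_\rho)=(ge)_\rho$ for $e\in\F$ is an isometry of $V$. It tends to $g$ as $\rho\to\rho_0$, so it lies in $\GG^+$. If $\F,\F'$ are consecutive, then $c_\F^{-1}c_{\F'}$ fixes four independent vectors and is trivial. Thus all the $c_\F$ are equal to one element $c$. For $e\in\F_\nu$ and a generator $a$,
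\[
c\rho(a)e_\rho=c(ae)_\rho=(gae)_\rho=\rho(gag^{-1})(ge)_\rho=\rho(gag^{-1})c\,e_\rho .
\]
These five vectors $e_\rho$ span $V$, which proves $(1)$.

\smallskip
$(2)$ Let $e,e'$ be the joints of $B_j$. They span a non-degenerate plane in $V$. Project $B_j$ to the orthogonal complement of $e_\rho,e'_\rho$ and normalize. This gives a ball $B_{j,\rho}$ near $B_j$ and orthogonal to $e_\rho$ and $e'_\rho$. Let $B'_{j,\rho}$ be the image under $\rho(u_j)$ of the closure of its complement. It is near $B_j'$ and orthogonal to $(g_\nu e)_\rho$ and $(g_\nu e')_\rho$.

The group $\Gamma_0$ has not moved, and it acts properly on $\Omega$. So only finitely many disjointness conditions need to be checked, and each is open. Hence the $\Gamma_0$-orbits of the perturbed balls form a $\Gamma_0$-truss. Proposition \ref{comb} shows that $\rho(\Gamma)$ is discrete and has the same presentation as $\Gamma$ on the corresponding generators.

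\smallskip
$(3)$ Let $z$ be a small rotation about the axis of $E_{B_1}$. It centralizes $E_{B_1}$, so replacing $u_1$ by $u_1z$ defines a representation that agrees with $\rho_0$ on $\Gamma_1$. The group $\Gamma_1$ contains the reflections in a basis of $V$, so its centralizer is finite. Therefore only finitely many $z$ give a representation conjugate to $\rho_0$.
\end{proof}

\section{Applications}\label{sec-app}

\subsection{A free product from a pinched prism}\label{sec-prism}
Use cylindrical coordinates $(x,d,\theta)$ on $\R^3$, where $d$ is the distance to the $x$-axis. Put $R=1/(2\sin\frac\pi7)=1.15\ldots$. Let $r_1,\dots,r_5$ be the reflections in, respectively,
\[
x=0,\qquad x=\tfrac12,\qquad\text{the unit sphere about }(0,R,0),\qquad\theta=\tfrac\pi7,\qquad\theta=0.
\]
Let $D\subset\R^3$ be the wedge $0\le x\le\frac12$, $0\le\theta\le\frac\pi7$ with the open unit ball about $(0,R,0)$ removed. The center of that ball is at distance $\frac12$ from the second and fourth mirrors. So $W=\langle r_1,\dots,r_5\rangle$ is a discrete Coxeter group \cite{Vin} with
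\[
m_{12}=\infty,\qquad m_{23}=m_{34}=3,\qquad m_{45}=7,
\]
and all other $m_{ij}$ equal to $2$. The Gram determinant of the unit normals $e_1,\dots,e_5$ is $-\frac14\sin^2\frac\pi7$. Thus they form a basis of $V$. As the diagram is connected, $W$ acts irreducibly on $V$, and $\Lambda(W)$ lies in no round $2$-sphere.

Since $R>1$, the mirrors through any point of $D$ generate a finite group. The $W$-translates of $D$ therefore form a locally finite tiling of an open subset of $\Omega(W)$, with $D$ as a strict fundamental domain. Put
\[
Q=\langle r_1,r_2,r_4,r_5\rangle,\qquad\sigma=r_2r_1.
\]
The group $Q$ is the stabilizer of $\infty$, and it contains with finite index the group generated by the unit translation $\sigma$ along the axis.

Abstractly, $W$ is a cocompact lattice in $\Isom(\Hy^3)$. Indeed, the orthoscheme $[3,3,7]$ in $\Hy^3$ has three finite vertices and one hyperideal vertex. Truncating the latter gives a compact prism with the Coxeter diagram above.

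Let $W^+=W\cap\GG^+$. Lemma \ref{fiber} gives a finite index subgroup $H<W^+$, normal in $W$, and a closed surface group $K\lhd H$ with $H/K\cong\Z$ and $K\cap\langle\sigma\rangle=1$. As $K$ is torsion-free, $K\cap Q=1$. The group $N=[H,H]$ lies in $K$ and is normal in $W$. Hence
\[
\infty\in\Lambda(W)=\Lambda(K)=\Lambda(N).
\]

Let $t$ be the dilation of $\R^3$ by the factor $100$ about the origin. It commutes with $r_1,r_4,r_5$, and $t\sigma t^{-1}=\sigma^{100}$. So $\phi(q)=tqt^{-1}$ defines an injective endomorphism of $Q$. Following \cite{HMS}, put
\[
G=W*_\phi=\langle W,t\mid tqt^{-1}=\phi(q),\ q\in Q\rangle,\qquad\Gamma_0=\langle K,t\rangle<\GG^+.
\]
The group $G$ comes with an evident representation in $\GG$. Let $x_0=(0,5,0)$.

\begin{lemma}\label{pingpong}
\begin{enumerate}
\item $\Gamma_0$ is discrete and equals $K*\langle t\rangle$.
\item There is a $W$-invariant open set $\Theta\subset\Omega(\Gamma_0)$ such that each of the orbits $Wx_0$ and $Wt^{-1}x_0$ lies in a single component of $\Theta$.
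\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
A=\{\tfrac1{10}<d<3\},\qquad O=\{3<d<10\},\qquad Z=\{d\le\tfrac3{100}\}\cup\{d\geq10\}
\]
be subsets of $\R^3$. The third mirror lies in $A$, so $\R^3\setminus A\subset QD$. Suppose $y$ and $wy$ both lie in $\R^3\setminus A$, with $w\in W$. Moving both into $D$ by $Q$ makes them equal, and the stabilizer of the resulting point lies in $Q$. So $w\in Q$. Also $wy\neq\infty$ for $y\in\Omega(W)$. Consequently
\[
k(\R^3\setminus A)\subset A\qquad\text{for }1\neq k\in K.
\]

For $j\neq0$ the sets $t^jA$ and $t^jO$ miss $A\cup O$. By induction, a reduced word $\gamma$ in $K*\langle t\rangle$ maps $O$ into $A$ if it begins with a letter of $K$, and into $t^jA\cup t^jO$ if it begins with $t^j$. Thus $\gamma O\cap O=\emptyset$, which proves $(1)$.

We have $t^jA\subset Z$ for $j\neq0$, and $t^jx_0\in Z$ for $j\neq0,-1$. The same description of reduced words gives
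\[
\Gamma_0x_0\subset Kx_0\cup Kt^{-1}x_0\cup KZ.
\]
Put $\Theta=W(D\setminus Z)$. It is open, and it misses $WZ=W(Z\cap D)$ because $D$ is a strict fundamental domain. So $\Gamma_0x_0$ does not accumulate in $\Theta$, and $\Theta\subset\Omega(\Gamma_0)$. Each of the points $x_0$ and $t^{-1}x_0$ lies on the first and fifth mirrors. It can be joined within $D\setminus Z$ to the other three by varying one of the coordinates $x,d,\theta$. This proves $(2)$.
\end{proof}

\subsection{Rigidity of the ambient group}
Let $W^+$, $Q^+$ and $G^+$ denote the orientation-preserving subgroups. Then $G^+$ is the HNN extension of $W^+$ along $\phi|_{Q^+}$ with stable letter $t$.

\begin{prop}\label{rigid}
$H^1(G^+,\g)=0$.
\end{prop}

\begin{proof}
By Shapiro's lemma it suffices to show that $H^1(G,\g)=0$ and $H^1(G,\g\otimes\varepsilon)=0$, where $\varepsilon$ is the orientation character. Identify $\g$ with the space of alternating forms on $V$. Let $z$ be a cocycle of either kind. It is a coboundary on each finite group $\langle r_i,r_j\rangle$, that is, whenever $\{i,j\}\neq\{1,2\}$. We first show that it is a coboundary on $W$.

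\smallskip
\noindent{\bf Case 1. Coefficients in $\g$.}
The cocycle is a first-order deformation of the representation, and gives velocities $\dot e_i$. By the remark just made, all the products $\langle e_i,e_j\rangle$ are stationary except possibly $y=-\langle e_1,e_2\rangle$, whose value is $1$. The trace of $\sigma^k$ on $V$ is $3+2T_{2k}(y)$, where $T_{2k}$ is the Chebyshev polynomial. Its derivative is $8k^2\dot y$. Since $\sigma$ and $\sigma^{100}$ are conjugate in $G$, we get $\dot y=0$. The whole Gram matrix of the basis $e_i$ is thus stationary. So $\dot e_i=Xe_i$ for a single $X\in\g$, and $z$ is a coboundary on $W$.

\smallskip
\noindent{\bf Case 2. Coefficients in $\g\otimes\varepsilon$.}
Now $z(r_i)$ is an $r_i$-invariant form, so it is determined by its restriction to $e_i^\perp$. The coboundary of a form $\omega$, evaluated at $r_i$, restricts on $e_i^\perp$ to $-2\omega$. Hence $z(r_i)$ and $z(r_j)$ agree on $e_i^\perp\cap e_j^\perp$ whenever $\{i,j\}\ne\{1,2\}$.

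Let $f_1,\dots,f_5$ be the basis dual to the $e_i$. For $k\neq l$, the three numbers $z(r_i)(f_k,f_l)$ with $i\notin\{k,l\}$ are equal, because at most one pair among three indices is $\{1,2\}$. Define $-2\omega(f_k,f_l)$ to be their common value. Then $z$ is the coboundary of $\omega$ on $W$.

\smallskip
In both cases we may now assume $z|_W=0$. The relations $tq=\phi(q)t$ show that $z(t)$ is invariant under $\phi(Q)$, which is generated by reflections in four independent vectors. In Case 1 these vectors lie in the kernel of the form $z(t)$. In Case 2 the form $z(t)$ vanishes on the orthogonal complement of each of them. Either way $z(t)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
We first take $n=4$.

\smallskip
\noindent{\bf Step 1. Choice of locks.}
Fix a finite symmetric generating set $S$ of $W^+$, and a finite presentation of $W^+$ whose relators are positive words in $S$. We arrange that $S$ contains generators of $K$, and that it contains $q$ and $\phi(q)$ for each $q$ in a finite generating set $S_Q$ of $Q^+$.

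Let $F<N$ be given by Lemma \ref{central}. Let $F_1<N$ be generated by $F$ and its conjugates by all suffixes of the relators. For $g\in S$ put
\[
F_g=\langle F_1,\,tF_1t^{-1}\rangle\ \text{ if }g\in\phi(S_Q),\qquad F_g=F_1\ \text{ otherwise}.
\]

We check that $(g,F_g)$ is a lock when $g\notin\Gamma_0$. Since $g$ normalizes $N$ and preserves $\Theta$, we have $gF_1g^{-1}<\Gamma_0$ and $\Theta\subset\Omega\cap g^{-1}\Omega$. By Lemma \ref{pingpong}, $F_1$ preserves the component of $\Omega\cap g^{-1}\Omega$ containing $x_0$. If $g=tqt^{-1}$, then $g$ also normalizes $tNt^{-1}$ and preserves $t\Theta\subset\Omega$. The orbit $tWt^{-1}x_0$ lies in one component of $t\Theta$. So $tF_1t^{-1}$ preserves the component of $x_0$ as well.

Let $\Gamma$ and $\rho_0$ be given by Theorem \ref{lock} for these locks. Then $\Gamma$ is hyperbolic and $\rho_0$ is not locally rigid.

\smallskip
\noindent{\bf Step 2. Stability.}
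Let $\rho$ be near $\rho_0$. For each $g\in S$ there is $c_g$ near $g$ with
\[
c_g\,\rho(a)\,c_g^{-1}=\rho(gag^{-1})\qquad\text{for all }a\in F_g .
\]
For $g\notin\Gamma_0$ this is Theorem \ref{lock}(1), and for $g\in\Gamma_0$ we take $c_g=\rho(g)$.

If $g_1\cdots g_l$ is a relator, the choice of $F_1$ shows that $c_{g_1}\cdots c_{g_l}$ centralizes $\rho(F)$. This product is near $1$, so it is trivial by Lemma \ref{central}. Thus $g\mapsto c_g$ defines a representation of $W^+$, which agrees with $\rho$ on $K$.

For $q\in S_Q$ and $a\in F$, both $c_{\phi(q)}\rho(t)$ and $\rho(t)c_q$ conjugate $\rho(a)$ to $\rho(tqaq^{-1}t^{-1})$. Both are near $tq$, so they are equal, again by Lemma \ref{central}.

Therefore $\rho|_{\Gamma_0}$ extends to a representation of $G^+$ near the given one. By Proposition \ref{rigid} and Weil's theorem, after conjugating $\rho$ by an element near $1$ we have $\rho=\rho_0$ on $\Gamma_0$. By Theorem \ref{lock}(2), $\rho$ is discrete and faithful.

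\smallskip
\noindent{\bf Step 3. The boundary behavior.}
Keep $\rho$ normalized as in Step 2. The subgroups $K$ and $\langle t\rangle$ are retracts of $\Gamma$, hence undistorted and quasiconvex. They intersect trivially, so their limit sets in $\partial\Gamma$ are disjoint \cite{Sho}. Choose $k_j\in K$, convergent in $\partial\Gamma$, with $k_jo\to\infty$. We also have $t^jo\to\infty$, and $\infty$ is conical, being the attracting point of $t$. By Proposition \ref{jklo} there is no Cannon--Thurston map.

If $\rho(\Gamma)$ were geometrically finite, so would be its undistorted subgroup $K$ \cite{Hru}. The point $\infty\in\Lambda(K)$ has trivial stabilizer in $K$, so it would be conical for $K$. This is impossible, since it is a parabolic fixed point of the discrete group $W>K$.

\smallskip
\noindent{\bf Step 4. Higher dimensions.}
For $n\geq5$, let $\iota$ be the involution of $\Hy^n$ whose fixed set is $\Hy^4$, and consider $\Gamma\times\langle\iota\rangle$. After a small conjugation, a nearby representation sends $\iota$ to $\iota$. It then takes values in $\GG\times O(n-4)$, and its $\GG$-component on $\Gamma$ is near $\rho_0$. All the assertions follow from the case $n=4$. \qed

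\subsection{A torsion-free example}
Let $\Delta<\GG$ be the reflection group of the compact right-angled $120$-cell. A \emph{wall} is the mirror of a reflection in $\Delta$. Distinct walls are orthogonal or at positive distance.

Every geodesic line crosses some wall transversally. By compactness, every sufficiently long geodesic segment crosses a wall at an angle bounded away from $0$. This has two standard consequences (compare \cite{ALR}).
\begin{enumerate}
\item[(a)] Each point of $S^3$ lies in the interior of arbitrarily small balls bounded by walls.
\item[(b)] If $X\subset\Hy^4$ is closed and convex, the intersection of the half-spaces that contain $X$ and are bounded by walls lies in a bounded neighborhood of $X$.
\end{enumerate}

Fix a wall $\Pi$, and let $\Omega^\pm$ be the two open balls complementary to $\partial\Pi$. By Lemma \ref{fiber} there is a torsion-free $L<\Delta$ that preserves $\Omega^\pm$, acts cocompactly on $\Pi$, and has a closed surface subgroup $K\lhd L$ with $L/K\cong\Z$.

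Use (a) to cover paths in $\Omega^+$ representing generators of $K$ by finitely many balls bounded by walls, and put a smaller such ball in each overlap. Taking $K$-translates gives a $K$-invariant family $\mathcal B$ of balls in $\Omega^+$, bounded by walls, with finitely many orbits. Any two of its members are connected by a sequence of members in which consecutive ones are nested.

Apply (b) to a neighborhood of $\Pi$ so large that its interior meets $\partial\hat b$ for every $b\in\mathcal B$. We get an $L$-invariant convex right-angled polyhedron $C$ with $C/L$ compact. For $b\in\mathcal B$ let $W_b$ be generated by the reflections in those facets of $C$ that meet the interior of $\hat b$. If $b\subset b'$ then $W_b\le W_{b'}$. Let $T$ be the set of all facets used for some $b$, and $W_T$ the group they generate. Put
\[
\Gamma_T=W_T\rtimes K<\Delta .
\]
This group is finitely generated, because $T/K$ is finite.

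\begin{lemma}\label{vrigid}
$H^1(\Gamma',\g)=0$ for every finite index subgroup $\Gamma'$ of $\Gamma_T$.
\end{lemma}

\begin{proof}
The set $C\cap\hat b$ is a compact right-angled polytope, and $W_b$ is generated by the reflections in all its facets except the one in $\partial\hat b$. So $W_b$ acts cocompactly on the convex set $W_b(C\cap\hat b)$, whose boundary is totally geodesic. Kerckhoff and Storm \cite{KS} proved that the holonomy of a compact hyperbolic manifold of dimension at least four with totally geodesic boundary is infinitesimally rigid. By transfer, $H^1(W',\g)=0$ for every finite index subgroup $W'\le W_b$.

By compactness some facet of $C\cap\hat b$ misses $\partial\hat b$. So $\Lambda(W')$ contains two distinct round $2$-spheres, and $\g^{W'}=0$ by Lemma \ref{central}.

Form a graph whose vertices are the $\Gamma_T$-conjugates of the groups $W_b$, joining two of them if one contains the other. The vertices $W_b$ span a connected $K$-invariant subgraph. Each generating reflection of $W_T$ fixes one of these vertices. So the graph is connected.

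Let $z$ be a cocycle on $\Gamma'$. For each vertex $P$ there is a unique $X_P\in\g$ whose coboundary equals $z$ on $P\cap\Gamma'$. By uniqueness and connectedness, $X_P$ does not depend on $P$. Subtracting its coboundary, we may assume that $z$ vanishes on every $P\cap\Gamma'$. For $\gamma\in\Gamma'$ and $w\in P\cap\Gamma'$ we then have
\[
0=z(\gamma w\gamma^{-1})=z(\gamma)-\gamma w\gamma^{-1}\cdot z(\gamma).
\]
So $z(\gamma)$ is invariant under $\gamma(P\cap\Gamma')\gamma^{-1}$, and is zero.
\end{proof}

\begin{lemma}\label{hyp}
$\Gamma_T$ is hyperbolic and is not convex cocompact.
\end{lemma}

\begin{proof}
Let $W_C$ be the reflection group of $C$. Then $W_C\rtimes L$ is a cocompact lattice. Its subgroup $L$ is quasiconvex. It is also almost malnormal, since the walls $w\Pi$, $w\in W_C$, are at positive distance from one another. So the lattice is hyperbolic relative to $L$ \cite[Theorem 7.11]{Bow}.

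The lattice acts on the Cayley graph $X$ of $W_C$, with finitely many orbits of edges, finite edge stabilizers, and the conjugates of $L$ as vertex stabilizers. Therefore $X$ is fine and hyperbolic \cite{Bow,MPW}. The Cayley graph of the special subgroup $W_T$ is a convex subgraph of $X$, so it too is fine and hyperbolic. The group $\Gamma_T$ acts on it with finitely many orbits of edges, finite edge stabilizers, and the conjugates of $K$ as vertex stabilizers. Thus $\Gamma_T$ is hyperbolic relative to $K$. Since $K$ is hyperbolic, so is $\Gamma_T$ \cite[Corollary 2.41]{Osi}.

The retract $K$ is undistorted in $\Gamma_T$. It is not convex cocompact, because $\Lambda(K)=\partial\Pi$ and $\Pi/K$ is not compact. So $\Gamma_T$ is not convex cocompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\Gamma'<\Gamma_T\cap\GG^+$ be torsion-free of finite index. It is purely loxodromic, since $\Delta$ is cocompact. The facets in $T$ lie on the positive side of $\Pi$, so $\Omega^-\subset\Omega(\Gamma')$.

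Choose a ball $B_0\subset\Omega^-$ disjoint from its other $\Gamma'$-translates, and disjoint balls $B_\pm$ in its interior. Let $\tau\in\GG^+$ map the complement of $B_-$ onto the interior of $B_+$. By Klein's combination theorem, $\Gamma=\langle\Gamma',\tau\rangle$ is discrete and equals $\Gamma'*\langle\tau\rangle$. An element not conjugate into a factor has a conjugate that maps $B_0$ into its interior. So $\Gamma$ is purely loxodromic. It is torsion-free and hyperbolic by Lemma \ref{hyp}. Varying the translation length of $\tau$ shows that the inclusion $\rho_0$ is not locally rigid.

Let $\rho$ be near $\rho_0$. By Lemma \ref{vrigid} and Weil's theorem, after a small conjugation $\rho=\rho_0$ on $\Gamma'$. The preceding paragraph applies to $\rho(\tau)$, with $B_+$ slightly moved. So $\rho$ is discrete, faithful and purely loxodromic. If it were geometrically finite, it would be convex cocompact, and so would the free factor $\Gamma'$. This contradicts Lemma \ref{hyp}.
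\end{proof}

\subsection{Questions}
In both constructions the relations of $\Gamma$ hold a geometrically infinite subgroup in place. The methods therefore say nothing about groups with few relations.

\begin{question}
Does either part of Question \ref{qn} fail for free groups, or for closed surface groups?
\end{question}

\begin{question}
Can the group in Theorem \ref{thmA} be taken torsion-free?
\end{question}

\end{document}
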